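\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{Lemma}[teo]{Lemma}
\newtheorem{Proposition}[teo]{Proposition}
\newtheorem{Definition}[teo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Non-integrable hessians for nonlinear elliptic equations: a construction in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For every $p>0$ and every $d\ge4$, we construct a smooth uniformly elliptic operator $F$ and a viscosity solution of $F(D^2u)=0$ in the unit ball of $\R^d$ whose hessian is not locally in $L^p$. In particular, solutions need not belong to $W^{2,1}$. Their gradients may also fail to have $\alpha$ derivatives in $L^p$, for any given $\alpha>3/5$. In dimension four this happens for an open set of boundary data. As an application, we show that the $W^{2,p}$ estimates for asymptotically convex operators must depend on the rate of convergence to the recession function, however small $p$ is.
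\end{abstract}

\section{Introduction}

This article concerns the integrability of the second derivatives of viscosity solutions to uniformly elliptic equations
\begin{equation}\label{eq}
F(D^2u)=0\quad\text{in }B_1\subset\R^d,
\end{equation}
when no convexity of any kind is imposed on $F$.

Solutions of \eqref{eq} are of class $C^{1,\gamma}$, by the theory of Krylov and Safonov \cite{KS}. They are classical if $d=2$ \cite{Ni}, or if $F$ is convex or concave \cite{Ev,Kr}. Caffarelli \cite{Ca} developed the $W^{2,p}$ theory for convex operators, and Pimentel and Teixeira \cite{PT} showed that convexity is needed only for the recession function $F^*(M)=\lim_{\mu\to0}\mu F(\mu^{-1}M)$. For a general operator one has the $W^{2,\delta}$ estimate of Lin \cite{Lin}, see \cite[Chapter 7]{CC}, in which $\delta>0$ is small and depends on the ellipticity constants.

Singular solutions were discovered by Nadirashvili and Vl\u{a}du\c{t} \cite{NV07,NV08}. The dimension was lowered to five in \cite{NTV,NV13}, and very recently to four by Kim \cite{Kim}. These solutions have an isolated singularity, near which $|D^2u|\le C|x|^{-1}$. Chu \cite{Chu} obtained large singular sets in dimension five, with bounded hessians. All these examples belong to $W^{2,p}$ for every $p<4$. They leave room for a general $W^{2,2}$ or $W^{2,1}$ theory of \eqref{eq}.

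Hessians of very low integrability are known for supersolutions \cite{ASS,NT} and for linear equations with measurable coefficients \cite{LST}. In those problems each hessian has to satisfy an inequality by itself. Equation \eqref{eq} is much more rigid, since the hessians at \emph{any two} points must have an indefinite or zero difference. We prove that this rigidity does not produce any exponent of integrability independent of the ellipticity. Let $\operatorname{Reg}(u)$ be the largest open set on which $u$ is of class $C^2$.

\begin{teo}[Failure of $W^{2,p}$ regularity]\label{main}
Let $d\ge4$, $p>0$ and $3/5<\alpha<1$. There are a uniformly elliptic operator $F\in C^\infty(\mathcal S(d))$, with $F(0)=0$, and a viscosity solution $u\in C(\overline B_1)$ of \eqref{eq} such that
\[
\int_{B_{1/2}\cap \operatorname{Reg}(u)}|D^2u|^p=\infty,\qquad
\int_{B_{1/2}}\int_{B_{1/2}}\frac{|Du(x)-Du(y)|^p}{|x-y|^{d+\alpha p}}\,dx\,dy=\infty .
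\]
If $d=4$, the same is true of every solution whose boundary values are sufficiently close to those of $u$ in the uniform norm.
\end{teo}

By Lin's estimate, $F$ has to depend on $p$. The case $p=1$ shows that $D^2u$ need not be a measure. Our construction uses four variables in an essential way, and we do not know whether the theorem holds for $d=3$.

Several ingredients have predecessors. Building the operator from a prescribed set of hessians is the method of \cite{NV07}; our formula for $F$ is close to the one in \cite{Chu}, where localized perturbations of a cubic polynomial also appear. Amplifying one direction at a time is familiar from convex integration \cite{MS,CFM,LST}. The overlapping modes of Section \ref{sblock} recall the examples of Pli\'s and Miller \cite{Pl,Mi}, and diffusions confined to thin sets go back to Safonov \cite{Saf}. What is new is the oscillating block of Proposition \ref{block} and the arbitrarily strong improvement of flatness of Proposition \ref{flat}.

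Section \ref{ssetup} fixes the terminology and describes the strategy. Section \ref{stools} collects three geometric lemmas. The improvement of flatness is proved in Section \ref{sflat}, and the oscillating block is built in Section \ref{sblock}. We prove Theorem \ref{main} in Section \ref{sproof}, and return to asymptotically convex operators in Section \ref{slast}.

\section{Set-up and outline of the proof}\label{ssetup}

We write $\mathcal S(d)$ for the symmetric matrices, $|M|$ for the operator norm, $A:M=\operatorname{tr}(AM)$, and $M>0$ when $M$ is positive definite. An operator is uniformly elliptic if $\mathcal P^-(M-N)\le F(M)-F(N)\le\mathcal P^+(M-N)$, where $\mathcal P^\pm$ are the Pucci operators with some constants $0<\lambda\le\Lambda$.

We use the solvability of the Dirichlet problem, the comparison principle and the Evans--Krylov theorem, see \cite{CC,CIL}. We also use that a $C^{1,1}$ function with $F(D^2u)\le0$ almost everywhere is a viscosity supersolution \cite{Li}, and the following result.

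\begin{teo}[Savin \cite{Sa}]\label{savin}
Let $G(M,\xi)$ be continuous and nondecreasing in $M$, with $G(0,\xi)=0$. Suppose that on $\{|M|\le\delta\}\times B_1$ it is $(\lambda,\Lambda)$-elliptic and has $C^2$ norm at most $K$. There are $c_0,\gamma>0$, depending only on $d,\lambda,\Lambda,\delta,K$, such that every viscosity solution of $G(D^2v,\xi)=0$ in $B_1$ with $|v|\le c_0$ satisfies $\|v\|_{C^{2,\gamma}(B_{1/2})}\le\delta$.
\end{teo}

It suffices to treat $d=4$: in higher dimensions one adds $\sum_{i>4}M_{ii}$ to the operator and keeps the solution. Points of $\R^4$ are written $\xi=(s,x,y,t)$, and $\bar\xi=(s,x,y)$. The construction is based on the cubic
\[
P=x\,q,\qquad q=sy+t^2 .
\]

\begin{Definition}
A function $u\in C^2(\R^4)$ is \emph{admissible} if $D^2u(\xi)-D^2u(\xi')$ has eigenvalues of both signs whenever $\xi\ne\xi'$.
\end{Definition}

The cubic $P$ is admissible, since $P_{ss}=P_{xx}=0$ and $(P_{xy},P_{sy},P_{sx},P_{xt})=(s,x,y,2t)$. If $Q$ is an admissible cubic form and $\|D^3f\|_\infty$ is small, then $Q+f$ is admissible.

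Every equation of the form \eqref{eq} is invariant under the \emph{symmetries}
\begin{equation}\label{sym}
u(\xi)\mapsto\mu^{-2}u(\mu\xi+\xi_0)+\text{affine}.
\end{equation}
Cutoff functions are smooth and take values in $[0,1]$. Unless stated otherwise, $c$ and $C$ are positive absolute constants.

\subsection{Outline of the proof}

We design $F$ so that every solution close to $P$ contains many small copies of $P$ with much larger hessians.

The gain comes from a perturbation of $P$ of size $m$, oscillating at scale $\sqrt m$ in $s,x,y$ and at scale $m$ in $t$. On a fraction of the volume that does not depend on $m$, it keeps the oscillation of the hessian of order one in three directions and raises it to order $1/m$ in the fourth. After four generations, with the variables permuted cyclically, the scaling is isotropic again. This is why the final operator is uniformly elliptic.

The oscillating functions only serve as barriers, so a true solution follows them with an error. We remove this error by prescribing $F$ near the hessians of $P$ so that solutions are strongly attracted to $P$, modulo the symmetries \eqref{sym}. Finally, the hessians of each generation are moved away from those of earlier generations by raising one diagonal entry and lowering another.

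\section{Some geometric tools}\label{stools}

\begin{Lemma}\label{bump}
There is $w\in C_c^\infty(\R^2)$, equal to $\frac12(z_1^2-z_2^2)$ near the origin, with $-\frac14\le w_{11}\le1$ and $-1\le w_{22}\le\frac14$.
\end{Lemma}
\begin{proof}
Take $f\in C_c^\infty(\R)$ with $f(z)=z^2/2$ near $0$ and $-\frac14\le f''\le1$, and a cutoff $\chi$ equal to one on $[-1,1]$. Set $w=\chi(z_2/L)f(z_1)-\chi(z_1/L)f(z_2)$. For large $L$, the two terms of $w_{11}$ have disjoint supports and the second is $O(L^{-2})$. The same applies to $w_{22}$.
\end{proof}

We call $v=\frac12(z_1^2-z_2^2)-L^2w(z/L)$ a \emph{flattened saddle}. It vanishes on any given bounded set if $L$ is large, and it satisfies $0\le v_{11}\le\frac54$ and $-\frac54\le v_{22}\le0$. Its \emph{core} is the support of $w(\cdot/L)$.

The next lemma connects a cubic to $P$, with a one-sided control on the hessian.

\begin{Lemma}\label{path}
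Let $Q$ be an admissible cubic form such that $\mathsf A:D^2Q|_{e_x^\perp}\equiv0$ for some $3\times3$ matrix $\mathsf A>0$. There are an admissible smooth function $u_*$, balls $B_*\subset B^*\subset B_1$ centered at $0$, and numbers $\gamma,c_*>0$ such that:
\begin{enumerate}
\item[(i)] $u_*=Q$ outside $B^*$, $|D^2u_*|\le\frac12$ in $B^*$, and $u_*=P+\frac\gamma2|\xi|^2+\mathrm{const}$ in $B_*$;
\item[(ii)] at every point, $M=D^2u_*-\gamma I$ satisfies $M_{ss}\le0$ or $\lambda_{\min}(M|_{e_x^\perp})\le-c_*$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We first join $Q$ to $P$ by a path of admissible cubic forms whose hessians are nowhere positive definite on $e_x^\perp$. Since $q$ is indefinite, $P$ satisfies the hypothesis with some matrix $\mathsf A'$. A path of linear changes of variables in $e_x^\perp$ reduces us to $\mathsf A=\mathsf A'$.

Let $\mathcal H$ be the space of cubic forms annihilated by $\mathsf A$. For $\xi\ne0$, the map $R\mapsto D^2R(\xi)|_{e_x^\perp}$ sends $\mathcal H$ onto the five-dimensional space $\mathsf A^\perp$. Indeed, if $x\neq0$ one uses $x$ times a harmonic quadratic, and otherwise the fact that a directional derivative maps harmonic cubics onto harmonic quadratics. As $(0,1)\times S^3$ has dimension four, for almost every $R\in\mathcal H$ the hessian of $(1-\nu)Q+\nu P+\nu(1-\nu)R$ is nonzero on $e_x^\perp$ for all $0<\nu<1$ and $\xi\ne0$. It is then indefinite there. This gives the path.

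Let $\phi\in C_c^\infty(B_2)$ be radial with $\phi'(r)=r\chi_0(r)$, where $\chi_0$ is a nonincreasing cutoff equal to one on $[0,1]$. Then $D^2\phi\le I$, with equality in $B_1$. Let $\chi\in C_c^\infty(B_3)$ equal one on $B_2$. Fix $\delta$ small, take a fine partition $Q=Q_0,\dots,Q_k=P$ of the path, and put $f_i=\delta\phi+\chi\,(Q_i-Q_{i-1})$. The function $Q_{i-1}+f_i$ is admissible. Its hessian is at most $D^2Q_i+\delta I$ in $B_2$, with equality in $B_1$, and at most $D^2Q_{i-1}+\frac\delta2I$ outside $B_2$. Set
\[
u_*=Q+\sum_i r_i^3f_i(\xi/r_i),\qquad\gamma=\delta\sum_i r_i,\qquad 1\gg r_1\gg\dots\gg r_k .
\]
Each new term preserves admissibility: by scaling for two points in $B_{r_{i-1}}$, and by continuity when one point is outside this ball. In $B_{2r_k}$ we have $M\le D^2P$, so $M_{ss}\le0$. Elsewhere $M\le D^2Q_i-\frac12\delta r_kI$ for some $i$.
\end{proof}

The variations of $P$ under the symmetries \eqref{sym} span the ten-dimensional space
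\[
\mathcal E=\operatorname{span}\{1,x\}\cdot\operatorname{span}\{1,s,y,t,q\}.
\]
A direction $e$ is called \emph{null} if $e=e_x$, or if $e\perp e_x$ and $q(e)=0$. In both cases $P_{ee}\equiv0$.

\begin{Lemma}\label{cage}
There are a compact set $\mathcal K$, containing $0$ in its interior, and ten points of $\Gamma=\partial\mathcal K$, called vertices, such that:
\begin{enumerate}
\item[(i)] the vertices are the extreme points of a polytope containing $\mathcal K$;
\item[(ii)] any values at the vertices are taken by a unique element of $\mathcal E$;
\item[(iii)] every other point of $\Gamma$ is the midpoint of a segment in $\Gamma$ with null direction.
\end{enumerate}
\end{Lemma}
\begin{proof}
Choose coordinates $z=(z_0,z')\in\R\times\R^2$ on $e_x^\perp$ with $q=|z'|^2-z_0^2$, and unit vectors $n_1,n_2,n_3\in\R^2$ with zero sum. The functions
\[
p_\pm=\tfrac14(1-q)\pm\tfrac12z_0,\qquad r_i=\tfrac16(1+q)+\tfrac23\,n_i\cdot z'
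\]
form the basis of $\operatorname{span}\{1,s,y,t,q\}$ dual to the five points $(\pm1,0)$, $(0,n_i)$. So they add up to one, and $z$ is the corresponding average of these points. A computation shows that they map $\R^3$ bijectively onto the quadric
\[
\tfrac43p_+p_-=r_1r_2+r_2r_3+r_1r_3,\qquad p_++p_-+r_1+r_2+r_3=1.
\]
Segments in this quadric correspond to segments along which $q$ is affine, that is, to null segments.

Let $\mathcal K_0$ be the set where the five functions are nonnegative, and $\mathcal K=\mathcal K_0\times\{|x|\le1\}$. The vertices are the five points at heights $x=\pm1$. Then (i) and (ii) hold, and (iii) is clear when $|x|<1$. It remains to find a null segment in $\mathcal K_0$ through each point other than the five. This is trivial if all five functions are positive. Otherwise some $r_i$ vanishes, say $r_3$, and
\[
\begin{pmatrix}\frac43p_+&r_1\\ r_2&p_-\end{pmatrix}=v\otimes v'
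\]
for two nonnegative vectors. One of them has two positive entries, and we may vary it along a line while keeping the sum of the five coordinates equal to one.
\end{proof}

\section{A new improvement of flatness}\label{sflat}

Fix an annulus $\Omega=B_R\setminus\overline B_{r_0}$ with $B_{2r_0}\subset\mathcal K\subset B_{R/4}$, and an open set $\Omega'$ with $\Gamma\subset\Omega'\Subset\Omega$. Let $\mathcal A$ be the convex set of matrices $A>0$ of trace one with $A:D^2P\equiv0$. It is not empty, its closure contains $e\otimes e$ for every null unit vector $e$, and its elements annihilate $\mathcal E$. We write $\mathcal Iv$ for the element of $\mathcal E$ that agrees with $v$ at the vertices.

\begin{Lemma}\label{linear}
For every $\sigma>0$ there is $A\in C^\infty(\R^4;\mathcal A)$ such that every solution of $A(\xi):D^2v=0$ in $\Omega'$ with $|v|\le1$ satisfies $|v-\mathcal Iv|\le\sigma$ on $\Gamma$.
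\end{Lemma}
\begin{proof}
Fix $A_0\in\mathcal A$. By Lemma \ref{cage}(i) there are $c_0\in(0,1)$ and unit vectors $n_o$, one for each vertex $o$, such that the open set
\[
\mathcal O=\{\xi\in\Omega':\ n_o\cdot(\xi-o)>c_0|\xi-o|\ \text{for every vertex }o\}
\]
contains all of $\Gamma$ except the vertices. We shall have $A=A_0$ outside $\mathcal O$.

This alone implies
\begin{equation}\label{holder}
|v(\xi)-v(o)|\le C|\xi-o|^{c}.
\end{equation}
Indeed, suppose that $0\le v\le1$ in $B_{2r}(o)$. By the Harnack inequality for $A_0$, one of $v$ and $1-v$ is at least $c'>0$ on the part of $\partial B_r(o)$ where $n_o\cdot(\xi-o)\le c_0r/2$. By the maximum principle it lies above $\frac{c'}2\big(\frac{c_0}2-n_o\cdot\frac{\xi-o}r\big)$ in $B_r(o)$. So the oscillation decreases by a fixed factor in $B_{c_0r/4}(o)$, which gives \eqref{holder}.

Let $V_\delta$ be the $\delta$-neighborhood of the vertices. Take a smooth open set $D$ with $\Gamma\setminus V_\delta\subset D\Subset\mathcal O$, and a cutoff $g$ that vanishes on $V_\delta$ and equals one outside $V_{2\delta}$. For large $j$, solve
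\[
\min\{A:D^2\phi_j\ :\ A\in\mathcal A,\ A\ge I/j\}=0\ \text{ in }D,\qquad\phi_j=g\ \text{ on }\partial D .
\]
These functions are nonnegative, belong to $C^2(D)$ by the Evans--Krylov theorem, and decrease to an upper semicontinuous function $\phi$. We have $A:D^2\phi\ge0$ for every $A\in\mathcal A$. Thus $\phi$ is $A_0$-subharmonic, hence the pointwise limit of suitable mollifications, and these are convex along null segments. So $\phi$ is convex along null segments too.

By Lemma \ref{cage}(iii), for $\nu>0$ the maximum of $\phi+\nu|\xi|^2$ over $\Gamma\cap\overline D$ is attained on $\Gamma\cap\partial D$, where $g=0$. Hence $\phi=0$ on $\Gamma\cap\overline D$. By Dini's theorem, $\phi_j\le\delta$ there for some $j$.

Let $D'\Subset D$ be an open set that nearly exhausts $D$. A partition of unity gives a smooth field $A$, equal to $A_0$ outside $D$, with $A:D^2\phi_j\le\delta$ in $D'$. By \eqref{holder}, $|v-\mathcal Iv|\le C\delta^c$ in $V_{3\delta}$, so $|v-\mathcal Iv|\le C\phi_j+C\delta^c$ on $\partial D'$. The maximum principle gives
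\[
|v-\mathcal Iv|\le C\big(\phi_j+\delta(R^2-|\xi|^2)\big)+C\delta^c\quad\text{in }D'.
\]
It remains to take $\delta$ small.
\end{proof}

Let $\pi M\in\R^4$ be the point for which $D^2P(\pi M)$ is the orthogonal projection of $M$ on $D^2P(\R^4)$. Given $A$ and a small $\delta>0$, consider the piece of hypersurface
\[
\mathcal N=\{M:\ \pi M\in\overline\Omega,\ \ |M-D^2P(\pi M)|\le\delta,\ \ A(\pi M):M=0\}.
\]
It contains $D^2P(\overline\Omega)$, and its normal at $D^2P(\xi)$ is $A(\xi)$. For $M,M'\in\mathcal N$ and $\xi\in\R^4$,
\begin{equation}\label{NN}
A(\pi M):(M-D^2P(\xi))=0,\qquad |A(\pi M):(M-M')|\le C_A\delta|M-M'|.
\end{equation}
For small $\delta$, these differences therefore have eigenvalues of both signs comparable to their norms.

\begin{Proposition}[Improvement of flatness]\label{flat}
Given $\sigma>0$, there is a field $A$ with the following property. For every small $\delta$ there are $\tau>0$ and a compact subset $\mathcal N_0$ of the relative interior of $\mathcal N$ such that, if
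\begin{itemize}
\item $F$ is uniformly elliptic, with arbitrary constants, and $F=0$ on $\mathcal N_0$,
\item $F(D^2u)=0$ in $B_R$, and $|u-P|\le\e\le\tau$ in $\Omega$,
\end{itemize}
then $u\in C^2(\Omega')$ and $|D^2u-D^2P|\le\sigma$ in $\Omega'$. Moreover, a symmetry \eqref{sym} with $|\mu-1|+|\xi_0|\le C\e$ transforms $u$ into a solution $\tilde u$ with $|\tilde u-P|\le\sigma\e$ on $\Gamma$.
\end{Proposition}
\begin{proof}
Take $A$ from Lemma \ref{linear}, with $\sigma/2$ in place of $\sigma$. Fix $\Omega'\Subset\Omega''\Subset\Omega$, and let $\mathcal N_0$ be a neighborhood of $D^2P(\overline{\Omega''})$ in $\mathcal N$. Define $\widetilde F$ by
\begin{equation}\label{tilde}
F\big(M-\widetilde F(M)I\big)=0 .
\end{equation}
This operator is uniformly elliptic and has the same sign as $F$. Near $D^2P(\overline{\Omega''})$ it is smooth and determined by $\mathcal N_0$ alone.

We apply Theorem \ref{savin} to $u-P$ in small balls. For small $\tau$, independent of $F$, we find that $u-P$ is small in $C^{2,\gamma}_{\rm loc}(\Omega'')$, and so $D^2u\in\mathcal N$ near $\overline{\Omega'}$. Thus $v=(u-P)/\e$ solves $A(\pi D^2u):D^2v=0$ there. By the Schauder estimates, $v$ is bounded in $C^{2,\gamma}(\overline{\Omega'})$.

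As $\tau\to0$, any limit of such functions $v$ solves $A(\xi):D^2v=0$. Hence $|v-\mathcal Iv|\le3\sigma/4$ on $\Gamma$ if $\tau$ is small. Finally,
\[
\mu^{-2}P(\mu\xi+\xi_0)=\mu P+\xi_0\cdot DP+\text{affine},
\]
so a symmetry removes the term $\e\mathcal Iv$, with an error $O(\e^2)$ on $\Gamma$.
\end{proof}

\section{The oscillating block}\label{sblock}

This section uses two small absolute constants $a\ll b$, and four parameters
\[
1\gg\rho\gg\e_0\gg\e\gg m>0,
\]
each sufficiently small in terms of $a$, $b$ and the preceding parameters. We put $\ell=\sqrt m$ and $\eta=\rho^{13/4}$. The symbol $o(1)$ refers to $m\to0$, and the constants in $O(a)$ and $O(b)$ do not depend on $a$ and $b$. The fast variables are
\[
Z=(S,X,Y,T)=(s/\ell,\ x/\ell,\ y/\ell,\ t/m).
\]

\subsection{The profiles}

Set $g(S,Y)=\max\{-1,\min\{1,(1+Y)(|S|-1)\}\}$ for $Y>0$, $g=0$ for $Y\le0$, and
\[
\psi(S,Y)=\int_0^Y(Y-Y')\,g(S,Y')\,dY' .
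\]
Then $\psi\in C^{1,1}_{\rm loc}$, $\psi_{YY}=g$, and $\psi=\frac12Y_+^2$ for $|S|\ge2$. For $|S|<2$ and $Y>0$, with $Y_S=\big||S|-1\big|^{-1}-1$, we have
\begin{equation}\label{psi}
\begin{aligned}
\psi_{SS}&=\sgn(1-|S|)\,(Y-Y_S)_+(1+Y_S)^3,\\
\psi_{SY}&=\sgn(S)\int_0^{\min(Y,Y_S)}(1+Y')\,dY'.
\end{aligned}
\end{equation}
The purpose of this profile is that $\psi_{YY}=-\sgn\psi_{SS}$ wherever $\psi_{SS}\ne0$, however small $\psi_{SS}$ is.

We truncate it as $\Psi=\chi(Y)\psi+f(Y)$. Here $\chi$ is a cutoff with $\chi=1$ for $Y\le3$ and $\chi=0$ for $Y\ge4$. The function $f\in C_c^\infty(2,\infty)$ satisfies $f''\le1$ everywhere, $f''\le0$ on $[2,4]$, and $f''$ is very negative on $[3,4]$. Then
\begin{equation}\label{jump}
\begin{gathered}
\Psi_{YY}\le1,\qquad\Psi_{SS}>0\ \Rightarrow\ \Psi_{YY}\le-1;\\
\text{for }Y<2:\qquad\Psi_{YY}=g\ge-1,\qquad\Psi_{SS}<0\ \Rightarrow\ \Psi_{YY}=1 .
\end{gathered}
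\end{equation}
Choose $h\in C_c^\infty(\R)$ with $h(Y)=e^{-Y}$ on $[-2,2]$, $h''\ge-\frac15$ everywhere, and $|h|,|h''|\le\frac15$ on $[2,\infty)$. Choose $\beta\in C_c^\infty(\R)$ with $\beta''=-1$ on $[0,2]$. Let
\[
\omega(Y,T)=\big(1-T^2-(Y+\tfrac12)^2\big)_+\qquad(|T|\le\pi).
\]
For $|\vartheta|\le1$ and $z=(Y,T)\in[0,2]\times\R/2\pi\mathbb Z$, define a block diagonal matrix in the variables $(X;Y,T)$ by
\[
H(\vartheta,z)=\diag\big(-a\vartheta\omega^6,\ \ bD^2(e^{-Y}\cos T)+a\vartheta D^2(\omega^6)\big).
\]

\begin{Lemma}\label{three}
Suppose that $H(\vartheta_1,z_1)-H(\vartheta_2,z_2)\ge-\nu I$, with $\nu\ge0$. Put $\bar\omega=\max_i\omega(z_i)$ and $k=\bar\omega^4|\vartheta_1-\vartheta_2|$. Then $\bar\omega^2k\le C\nu$ and $|z_1-z_2|\le C(k+\nu)$.
\end{Lemma}
\begin{proof}
In this proof the constants do not depend on $a$ and $b$. The map $z\mapsto D^2(e^{-Y}\cos T)$ is a bi-Lipschitz embedding into the traceless matrices. The traceless part of a nonnegative matrix is bounded by its trace, so the second block gives
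\[
|z_1-z_2|\le C(ak+\nu)/b .
\]
For $Y\ge0$ one computes $\operatorname{tr}D^2(\omega^6)\ge12\omega^4$. If $\vartheta_1\le\vartheta_2$, the trace of the second block gives $12ak\le Ca|z_1-z_2|+2\nu$. If $\vartheta_1>\vartheta_2$, the first block gives $a\bar\omega^2k\le Ca\bar\omega^5|z_1-z_2|+\nu$. In both cases the claim follows, since $a\ll b$.
\end{proof}

Let $z_0=(\frac14,0)$ and $H_0=H(\frac12,z_0)$. By the lemma, every nonzero directional derivative of $H$ at $(\frac12,z_0)$ is indefinite, and no direction has zero derivative. By separation, there is a block diagonal matrix $\mathsf A>0$ with
\begin{equation}\label{crit}
\mathsf A:dH(\tfrac12,z_0)=0 .
\end{equation}
We mark the point $Z_0=(\frac1{10},\frac\pi3,\frac14,0)$. Near it the function
\[
\Phi=\psi(S,Y)+be^{-Y}\cos T+a\omega^6\cos X
\]
is smooth, with $\psi_{YY}=-1$ and $\psi_{SS}>0$. Let $M_0=D^2\Phi(Z_0)$, and let $Q$ be the cubic term of the Taylor expansion of $\Phi$ at $Z_0$.

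By \eqref{crit}, $\mathsf A:D^2Q|_{e_S^\perp}\equiv0$. Moreover, $Q$ is admissible. Indeed, if $D^2Q(Z)\ge0$, then $X=Y=T=0$ by the property of $dH$. The $YY$ entry then vanishes, and the $SY$ entry equals $(10/9)^3S$, so $S=0$.

\subsection{The block and its barriers}

We repeat the profiles as follows.
\begin{itemize}
\item Fix an interval containing the $Y$-supports of $\Psi,h,\beta,\omega$. Repeat these functions periodically over the translates of this interval that lie in $\{|y|\le1\}$, and extend them by zero. Points outside these periods are regarded as having $Y\ge2$.
\item Repeat $\Psi$ with period $4$ in $S$ over the periods that lie in $\{|s|\le1\}$. Elsewhere give it the value $\Psi(2,Y)$.
\item Let $N_0$ be the largest odd integer with $N_0\pi m\le1$, and call a point \emph{active} if $|T|<N_0\pi$. At active points let $\phi=1+\cos T$ and let $\omega$ be $2\pi$-periodic in $T$. At the other points let $\phi=\omega=0$.
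\end{itemize}
A \emph{cell} is a product of such periods in $S,Y,T$ and a period of $\cos X$. Inside a cell, $Z$ is read modulo the periods.

Next we choose some functions of the slow variables. Let $\zeta$ be a cutoff supported in $[-3,3]$ and equal to one on $[-2,2]$. Let $v^0(s,x)$ be a flattened saddle vanishing on $[-10,10]^2$. Let $\zeta_1(s,x)$ be a cutoff equal to one near the core of $v^0$, supported in a square $[-L_1,L_1]^2$, with $b\|h\|_\infty|D^2\zeta_1|\le1$. Let $v(y,s)$ be a flattened saddle vanishing on $[-L_1-1,L_1+1]^2$; thus $v_{yy}\ge0\ge v_{ss}$. Let $\zeta_2(y,s)$ be a compactly supported cutoff equal to one within distance one of the core of $v$.

Take $f_0\in C_c^\infty(\R)$ equal to $-x^2/2$ on $[-3,3]$, and a large number $L_2$. Put $\varphi_0=v^0$ for $|x|\le L_2$, and $\varphi_0=\frac12s^2\zeta(x/L_2)+L_2^2f_0(x/L_2)$ for $|x|\ge L_2$. The function
\[
\varphi=b\,\zeta_1(s,x)h(Y)+\zeta_2(y,s)\varphi_0(s,x)
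\]
satisfies
\begin{equation}\label{varphi}
\varphi=bh(Y)\ \text{ if }|s|,|x|\le10,\qquad\varphi_{ss}\varphi_{xx}\le0\ \text{ in the interior of }\{\zeta_2=1\}.
\end{equation}
Let $\kappa\in C_c^\infty(\R;[0,\frac12])$ be affine and increasing on $[-2,2]$. Take compactly supported cutoffs $\chi_2=1$ on $\supp\kappa$ and $\chi_1=1$ on $\supp\chi_2$. Take a cutoff $\chi_3$ supported in $\{\chi_2\ge\frac14\}$ and equal to one on $\{\chi_2\ge\frac12\}$. Define
\begin{align*}
G&=\zeta(s)\zeta(x)\chi_3(t)\,(\Psi-bh)+\varphi\,\phi+a\,\zeta(s/3)\,\vartheta\,\omega^6,\qquad\vartheta=\zeta(3x)\cos X,\\
G_0&=\tfrac12\chi_1(t)(s^2-x^2)+\tfrac12\chi_2(t)y^2+\kappa(t)v(y,s).
\end{align*}
We cut $G_0$ off in $\bar\xi$, far away from the projection of $\supp G$. Both functions are then supported in a ball of absolute radius, and we take $R$ so large that this ball lies in $B_{R/2}$. The block is
\[
U=P+\e_0G_0+\e mG .
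\]

To obtain barriers we need a spike. For $W\in\R^3$ let
\[
J(W)=\rho^3\big(1+\rho^{-2}\mathsf A^{-1}W\cdot W\big)^{-1/4}\zeta(|W|/\delta_0),
\]
where $\delta_0$ is a small absolute constant. Let $J''$ be the block diagonal part of $D^2J$. A direct computation gives, with $c$ independent of $\delta_0$,
\begin{equation}\label{spike}
\mathsf A:J''\le-c|J''|+C\rho^{7/2},\qquad|D^2J|\le C\rho,\qquad|J''|\ge c\rho\ \text{ in }B_\rho .
\end{equation}
Let $\mu(S)$ be a cutoff supported in $\{|S|\le1.95\}$ and equal to one on $\{|S|\le1.9\}$. Let $\mathcal J$ be the sum, over all cells that meet $\{|\bar\xi|\le\frac14\}$, of the two spikes $\mu(S)J(X\pm\frac\pi3,Y-\frac14,T)$. Set
\[
U^\pm=U\pm\e m\big(\rho^{10/3}\zeta(s)\zeta(x)\chi_3(t)\beta(Y)+\mathcal J\big).
\]

A cell is \emph{selected} if its marked point has $|\bar\xi|\le\e\rho^2$. We define $V^\pm$ in the same way as $U^\pm$, except that in selected cells the spike through the marked point is weakened: its factor $\mu(S)$ is replaced by
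\[
\rho^{1/4}\mu(S)\big[1+f_1\big((S-\tfrac1{10})/\rho\big)\big],
\]
where $f_1$ is a compactly supported cutoff with $f_1(S)=1-S^2$ near $0$. In both versions, the factor in front of $J$ varies only where $|\Psi_{SS}|\ge c$, by \eqref{psi}.

Let $\mathcal G^\pm$ be the set of hessians of $U^\pm$ and $V^\pm$ at the points of $B_R$ near which they are $C^2$; almost every point qualifies. The \emph{oscillation zone} is the union of the supports of the terms carrying the factor $\e m$. The hessians at its points satisfy
\begin{equation}\label{quad}
M_{ss}\ge\e_0/4,\qquad M_{xx}\le-\e_0/4 .
\end{equation}
To read a hessian in the fast variables, we put
\[
\widehat M=\e^{-1}\mathsf D\big(M-\e_0\diag(1,-1,1,0)\big)\mathsf D,\qquad\mathsf D=\diag(1,1,1,\ell).
\]
On $\mathcal G^\pm$ we have $|\widehat M|\le C/\e$.

\begin{Proposition}\label{block}
There are absolute constants $c_1$ and $C_1\ge1$ such that the following holds, with $\rho'=c_1\rho$, for all $M^\pm\in\mathcal G^\pm$.
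\begin{enumerate}
\item[(a)] The inequality $M^+-M^->\eta\e mI$ fails.
\item[(b)] The inequality $\widehat M^-|_{e_S^\perp}\le M_0|_{e_S^\perp}$ fails.
\item[(c)] If $\widehat M^+\ge M_0-\rho'I$, then $M^+$ is a hessian of $V^+$ at a point of a selected cell with $|Z-Z_0|\le C_1\rho'$. The same holds for $M^-$ and $V^-$ if $\widehat M^-\le M_0+\rho'I$.
\item[(d)] At all points of selected cells with $|Z-Z_0|\le C_1\rho'$,
\[
\pm\big(\widehat{D^2V^\pm}-M_0-D^2Q(Z-Z_0)\big)\le-\rho^2I .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Call a point \emph{inner} if $\omega>0$, $|x|\le1$ and $|s|\le9$. Only at inner points does the hessian depend on $X$.

\medskip\noindent\textbf{Step 1} (A three-dimensional inequality).
Consider an active point with $|s|,|x|<2$ and $0<Y<2$. There the block diagonal part of $\widehat M^\pm|_{e_S^\perp}$ is
\begin{equation}\label{red}
H(\vartheta,z)+(g\mp\rho^{10/3})\,e_Y\otimes e_Y\pm E+o(1),
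\end{equation}
where $E$ is the local value of $J''$ times a factor in $[0,1]$. We claim that the inequality
\begin{equation}\label{key}
H(\vartheta_1,z_1)-H(\vartheta_2,z_2)+E_1+E_2\ge\rho^{10/3}e_Y\otimes e_Y-o(1)I
\end{equation}
is impossible for any two such points and any two factors.

If $E_1=E_2=0$, Lemma \ref{three} shows that the left-hand side is $o(1)$, a contradiction. Otherwise one of the points $(\vartheta_i,z_i)$ is within $C\delta_0$ of $(\frac12,z_0)$, and the lemma bounds their distance by $C(|E_1|+|E_2|)+o(1)$. We pair \eqref{key} with $\mathsf A$ and use \eqref{crit} and \eqref{spike}:
\[
c\rho^{10/3}\le(C\delta_0-c)(|E_1|+|E_2|)+C\rho^{7/2}+o(1).
\]
This is false if $\delta_0$, and then $\rho$, are small.

\medskip
In Steps 2--4 we prove (a). Suppose that $N=M^+-M^->\eta\e mI$, where $M^\pm$ is a hessian at $\xi^\pm$. We write $\Delta$ for the value at $\xi^+$ minus the value at $\xi^-$, and we often use $N_{ij}^2\le N_{ii}N_{jj}$. Since $P+\e_0G_0$ is admissible, one of the points is in the oscillation zone. The entries $N_{ss},N_{xx},N_{yy}$ are $O(\e_0)$, and $(N_{xy},N_{sy},N_{sx})=\Delta\bar\xi+O(\e_0)$. Hence
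\begin{equation}\label{near}
|\Delta\bar\xi|\le C\e_0 .
\end{equation}

\noindent\textbf{Step 2} (Neither point is inner).
At both points $M_{tt}=O(\e/m)$, and
\begin{gather*}
M_{xx}=-\e_0\chi_1+O(\e m),\qquad M_{xt}=2t-\e_0\chi_1'x+O(\e),\\
M_{xs}=y+O(\e\ell),\qquad M_{xy}=s+O(\e\ell).
\end{gather*}
We have $\chi_1(t^+)=1$, since otherwise $\chi_2(t^+)=0$, $\chi_2(t^-)\ge\frac14$ and $N_{yy}<0$. Thus $N_{xx}\le C\e m$ and $|N_{xt}|\le C\e$. It follows that $|\Delta t|\le C\e_0$, so that $\chi_1=1$ near both points, and then that $|\Delta t|\le C\e$.

The argument for \eqref{near} now gives $|\Delta\bar\xi|\le C\e$ and $N_{ss},N_{yy}\le C\e$. The entries $N_{xs}$ and $N_{xy}$ then give $|\Delta s|+|\Delta y|\le C\e\ell$. So the slow variables, as well as $S$ and $Y$, differ by $O(\e)$ at the two points. Therefore
\[
N_{xx}=\e m\big(\varphi_{xx}\Delta\phi+O(\rho^{10/3})\big),\qquad\text{whence}\qquad\varphi_{xx}\Delta\phi\ge\eta/2 .
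\]
In particular $|t^\pm|\le2$. By \eqref{varphi}, $\varphi\phi$ is the only oscillating term near the two points, and
\[
N_{ss}=\e_0\Delta(\kappa v_{ss})+\e m\big(\varphi_{ss}\Delta\phi+O(\e)\big).
\]
If both points have $|s|,|y|\le L_1+1$, then $v_{ss}=0$ and $\varphi_{ss}\Delta\phi\le0$. So $N_{ss}\le C\e^2m$, a contradiction. Otherwise $\varphi=\zeta_2\varphi_0$ near both points, and
\[
N_{yy}=\e_0\Delta(\kappa v_{yy})+\e m\,\Delta(\varphi_{yy}\phi).
\]
If both points are outside the core of $v$, the inequalities $N_{ss},N_{yy}>0$ give $\e_0|\Delta\kappa|\le C\e m$. Hence $|\Delta\phi|\le C\e/\e_0$, again a contradiction.

In the remaining case $\zeta_2=1$ near both points. Then $\varphi_{yy}=0$ and $\varphi_{ss}\Delta\phi\le0$, so
\[
\theta:=\min\{\Delta(\kappa v_{ss}),\Delta(\kappa v_{yy})\}\ge\frac{\eta\e m}{2\e_0}.
\]
Let $\mathsf d=|\Delta s|+|\Delta y|$. Here $M_{xy}=s$ and $M_{xs}=y+O(\e m)$, so
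\[
\mathsf d^2\le C\e m\,(\mathsf d+|\Delta\kappa|+\e m).
\]
The functions $\sqrt{v_{yy}}$ and $\sqrt{-v_{ss}}$ are Lipschitz, being square roots of nonnegative functions with bounded second derivatives. For $0\le\kappa_1<\kappa_2\le1$ and real $\alpha_i$,
\[
\kappa_1\alpha_1^2-\kappa_2\alpha_2^2\le\min\Big\{|\alpha_1^2-\alpha_2^2|,\ \frac{(\alpha_1-\alpha_2)^2}{\kappa_2-\kappa_1}\Big\},
\]
and the first bound also holds for $\kappa_1=\kappa_2$. We apply this to $v_{yy}$ if $\Delta\kappa\le0$, and to $-v_{ss}$ otherwise. It gives $\theta\le C\mathsf d^2/(\mathsf d+|\Delta\kappa|)\le C\e m$. This is a contradiction, because $\e_0\ll\eta$.

\medskip\noindent\textbf{Step 3} (An inner point with $|s|>3/2$).
In this step and the next, one of the points, $\xi$, is inner. We call the other $\xi'$. At both,
\begin{equation}\label{diag}
\begin{aligned}
\widehat M_{TT}&=bh\phi''+O(a),\\
\widehat M_{YY}&=\tfrac{\e_0}\e(\chi_2-1)+\zeta(s)\chi_3\,(\Psi_{YY}-bh'')+bh''\phi+O(a).
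\end{aligned}
\end{equation}
At $\xi$ we have $h\cos T=h''\cos T\ge e^{-1/2}\cos1>0.3$. If $\xi'$ is not active, the first line forces $\xi'=\xi^+$, and the second then forces $\chi_2(t')>\frac12$. So in all cases $\chi_1=\chi_3=1$ at both points, and $N_{xx},N_{yy}\le C\e$.

Suppose that $|s|>3/2$ at $\xi$. Nothing depends on $S$ near the two points, so $N_{ss}\le C\e m$, $M_{sx}=y+O(\e\ell)$ and $M_{sy}=x+O(\e\ell)$. Hence $|\Delta x|+|\Delta y|\le C\e\ell$. If $|s|<4$, the entry $M_{ss}$ does not depend on $T$. Then $N_{ss}=O(\rho^{10/3})\e m$, a contradiction.

If $|s|\ge4$, then $\zeta(s)=0$ at both points. The point $\xi'$ must be active, since otherwise $\widehat N_{YY}<0$. The $(Y,T)$ block of $\widehat N$ equals $b\,\Delta D^2(e^{-Y}\cos T)+O(a)|\Delta T|+O(\e_0)$, where $\Delta T$ is taken modulo $2\pi$. Its positivity gives $|\Delta T|\le C\e_0$. Thus $N_{ss}=O(\e_0)\e m$, which is again a contradiction.

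\medskip\noindent\textbf{Step 4} (An inner point with $|s|\le3/2$).
At both points $\widehat M_{SS}$ has the sign of $\Psi_{SS}$, and it vanishes when $\Psi_{SS}$ does. Hence
\begin{equation}\label{either}
\Psi_{SS}(\xi^+)>0\qquad\text{or}\qquad\Psi_{SS}(\xi^-)<0 .
\end{equation}
Suppose first that $\xi'$ is not active, or that it has $Y\ge2$. By \eqref{diag}, at $\xi'$ we have $\widehat M_{TT}\ge-b/5+O(a)$ and $\widehat M_{YY}\le\Psi_{YY}+b/5+O(a)$. So $\xi'=\xi^+$. Now \eqref{jump} and \eqref{either} give $\Delta\Psi_{YY}\le0$, and $\widehat N_{YY}\le-b/10+O(a)<0$.

Hence both points are active and have $Y<2$. If one of them has $Y\le0$, then $\Psi_{SS}=g=0$ there. In this case \eqref{jump} and \eqref{either} give $\Delta g=-1$, and $\widehat N_{YY}=-1+O(b)<0$. If both have $0<Y<2$, they give $\Delta g\le0$, and \eqref{red} leads to \eqref{key}. This proves (a).

\medskip\noindent\textbf{Step 5} (Proof of (b), (c) and (d)).
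Suppose that $\widehat M^-\le M_0+\rho'I$ on $e_S^\perp$. The $TT$ and $XX$ entries of $M_0$ are negative, so the point is inner. Since $(M_0)_{YY}=-1+O(b)$, \eqref{diag} gives $g\le-1+O(b)$. Hence $|s|\le1$, $|S|<1$ and $Y>0$, and \eqref{red} applies. The inequality in (b) would now give \eqref{key}, with $(\vartheta_1,z_1)=(\frac12,z_0)$ and $E_1=0$. This proves (b).

Under either hypothesis of (c) we have $|\bar\xi|\le C\e_0$, as in \eqref{near}. If $\widehat M^+\ge M_0-\rho'I$, then $\widehat M^+_{SS}>0$ and $\widehat M^+_{YY}\ge-1+b/2$. By \eqref{jump} and \eqref{diag}, the point is active, with $0<Y<2$, $|S|<1$ and $g=-1$. So in both cases
\[
\pm\big(H(\vartheta,z)-H_0\big)+E\ge(g+1)\,e_Y\otimes e_Y-2\rho'I .
\]
By Lemma \ref{three}, the distance from $(\vartheta,z)$ to $(\frac12,z_0)$ is at most $C(|E|+\rho')\le C\rho$. Pairing with $\mathsf A$ gives $|E|+(g+1)\le C\rho'+C\rho^2\le C\rho'$, so this distance is at most $C\rho'$. If $c_1$ is small, the last inequality in \eqref{spike} excludes a spike with factor one. We are therefore at a weakened spike, and $(X,Y,T)$ is within $C\rho'$ of its marked value.

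At this point $\widehat M^\pm=D^2\Phi+O(\rho^{5/4})$, and the $YY$ entry of $\widehat M^\pm-M_0$ is $O(\rho')$. By \eqref{psi}, the $SS$ entry is $O(|S-\frac1{10}|+\rho')$, and the $SY$ entry has size at least $c|S-\frac1{10}|-C\rho'$. The $(S,Y)$ minor then gives $|S-\frac1{10}|\le C\rho'$. This proves (c), with $C_1$ independent of $c_1$.

Finally, at the points in (d) we have $\widehat{D^2U}=M_0+D^2Q(Z-Z_0)+O(\rho^2)$. If $c_1$ is small, the hessian of the weakened spike in the variables $Z$ is at most $-c\rho^{5/4}I$ there. This proves (d).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sproof}

\noindent\textbf{Step 1} (One generation).
By Lemma \ref{bump}, there is a function $W=\e_1w(s,x)\chi(y,t)$ supported in $B_{r_0/2}$ and equal to $\frac{\e_1}2(s^2-x^2)$ in a ball $B_{r_1}$. We fix $\e_1\ll r_1$ so that $P+W$ is admissible, and then a small $r>0$. The matrices
\[
D^x=\diag\big(r,\tfrac{r^2}2,r,r\big),\qquad D^s=\diag\big(\tfrac{r^2}2,r,r,\tfrac{r^{3/2}}{\sqrt2}\big)
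\]
map $B_R$ into $B_{r_1/2}$, and both satisfy $P(D\xi)=\frac{r^4}2P(\xi)$. Fix an integer $k_0\ge2$ with $2^{k_0-3}r^2\ge1$. All these constants are absolute.

The remaining parameters are chosen in the following order. First $\sigma>0$ is small, depending on $p$ and $\alpha$. We apply Proposition \ref{flat}, with $\sigma r^4/2$ in place of $\sigma$ and with $\delta\le\e_1/4$ small, to obtain $\mathcal N$ and $\tau$. Then we choose $\rho$, $\e_0$ and $\e$. Finally $n$ is a large integer, and
\[
n'=k_0n,\qquad m=\sigma^n .
\]
In expressions $e^{O(n)}$ the implied constant is absolute; factors that depend on the earlier parameters are absorbed because $n$ is large. In particular $me^{O(n)}\to0$ if $\sigma$ is small.

Let $D_j=D^x$ for $1\le j\le n$, and $D_j=D^s$ for $n<j\le n'$. Put $L_0=I$ and $L_j=D_1\cdots D_j$. For $f=U^\pm$ or $V^\pm$, set
\[
\mathcal U[f]=P+\sum_{j<n'}\big(\tfrac{r^4}2\big)^jW(L_j^{-1}\xi)+\big(\tfrac{r^4}2\big)^{n'}(f-P)(L_{n'}^{-1}\xi).
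\]
To pass to \emph{frame $j$}, we subtract the quadratic parts of the first $j$ terms of the sum, compose with $L_j$, and divide by $(r^4/2)^j$. A matrix $M$ in frame $j$ reads in frame $j-1$ as
\begin{equation}\label{frame}
\e_1\diag(1,-1,0,0)+\tfrac{r^4}2D_j^{-1}MD_j^{-1}.
\end{equation}
The linear part of this map doubles $M_{xx}$ if $j\le n$, and doubles $M_{ss}$ if $j>n$. It multiplies every other entry by at most $\sqrt{2r}$. For $j<n'$, let $\mathcal L_j$ be the set of matrices that reads in frame $j$ as
\[
\mathcal N\cup D^2(P+W)(B_R\setminus D_{j+1}B_R).
\]

We now place the next generation in the selected cells. Let $\Pi(S,X,Y,T)=(T,S,X,Y)$, and let $u_*$ be the function given by Lemma \ref{path} for the cubic $-Q\circ\Pi^{-1}$. Fix a small absolute constant $\varrho$ with $B_{2\varrho R}\subset B_*$. Frame $0$ of the next generation has the variable $\xi'=\Pi(Z-Z_0)/(\rho'\varrho)$. A matrix $M'$ in this frame corresponds to the matrix $M$ in frame $n'$ given by
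\begin{equation}\label{next}
\widehat M=M_0-\rho'\,\Pi^T(\gamma I+\varrho M')\Pi .
\end{equation}
This correspondence reverses the order. Define the following sets in frame $n'$.
\begin{itemize}
\item $\mathcal C$ consists of the matrices with $\widehat M=M_0-\rho'\Pi^TD^2u_*(\xi)\Pi$, where $\xi\in B^*\setminus B_{\varrho R}$.
\item $\mathcal L^\pm_{n'}$ consists of the hessians of $U^\pm$ in $B_R$, and of those of $V^\pm$ in $B_R$ outside the balls $Z_0+\rho'B^*$ of the selected cells.
\end{itemize}
The matrices in $\mathcal L_{n'}^+$ are called \emph{upper}, and those in $\mathcal L^-_{n'}$ \emph{lower}. The matrices in $\mathcal C$ and in $\mathcal L_j$, $j<n'$, are both upper and lower. Iterating \eqref{next}, we obtain the corresponding sets for generations $k=0,1,2,\dots$. The words upper and lower are exchanged each time that \eqref{next} is applied. A \emph{conflict} is an inequality $M^+>M^-$ between an upper matrix $M^+$ and a lower matrix $M^-$.

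\medskip\noindent\textbf{Step 2} (Conflicts within a generation).
We claim that a conflict within one generation can only involve $\mathcal L^+_{n'}$ and $\mathcal L^-_{n'}$. This remains true if $D^2P(\R^4\setminus B_R)$ is added to $\mathcal L_0$.

There is no conflict within $\mathcal L_j$, $j<n'$, by \eqref{NN}, the admissibility of $P+W$ and the smallness of $\delta$. There is none within $\mathcal C$, since $u_*$ is admissible.

By Lemma \ref{bump} and \eqref{frame}, the following holds in frame $j$, if we give $\mathcal C$ the index $n'$:
\begin{equation}\label{order}
\begin{aligned}
&M_{ss}\le0\le M_{xx}&&\text{on the sets with index less than }j,\\
&M_{ss}\ge\e_1/2,\quad M_{xx}\le-\e_1/2&&\text{on the sets with index greater than }j.
\end{aligned}
\end{equation}
This excludes conflicts between indices that differ by two or more. The matrices of $\mathcal C$ and of the oscillation zone satisfy \eqref{quad}, so they conflict with no set of smaller index.

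In frame $j$, the other matrices of index $j+1$ have size $O(\e_1+\sqrt r)$. A matrix of $\mathcal L_j$ that lies in $\mathcal N$, or is a hessian at a point outside $B_{r_1}$, has the form $D^2P(\xi)+O(\e_1)$ with $|\xi|\ge r_1$. The difference is then strictly indefinite. The remaining matrices of $\mathcal L_j$ read in frame $j+1$ as $D^2P(\xi)$ with $|\xi|\ge R$, and for these we use \eqref{NN} and admissibility. The claim follows.

We also record the following consequences of \eqref{frame} and \eqref{order}, in frame $0$. For $M\in\mathcal L_j$ with $j<n'$,
\begin{equation}\label{ladder}
M|_{e_x^\perp}\ge-CI,\qquad\text{and either}\quad M\le CI\quad\text{or}\quad M_{xx}\le-c2^n .
\end{equation}
By the choice of $k_0$, the matrices of index $n'$, and the zero matrix of frame $n'$, satisfy
\begin{equation}\label{far}
M_{ss}\ge c2^n,\qquad M_{xx}\le-c2^n .
\end{equation}

\noindent\textbf{Step 3} (No conflicts between generations).
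From one generation to the next, the variables change by $\Pi$ composed with a positive diagonal matrix. Since $\Pi$ is a cycle of length four, four generations give an isotropic scaling. It multiplies lengths by $\mathsf r$ and differences of hessians by $\mathsf K$, where
\begin{equation}\label{rates}
\mathsf r=e^{O(n)}\ell^3m=e^{O(n)}m^{5/2},\qquad\mathsf K=e^{O(n)}m^{-1}.
\end{equation}
The affine maps that carry matrices from a frame to a later frame of the same or the next generation have coefficients bounded by $e^{O(n)}$. The sets of one generation are bounded by $e^{O(n)}$ in the frames of the next. As $\mathsf K\ge2$, it follows that
\begin{equation}\label{past}
|M|\le e^{O(n)}\quad\text{in the frames of generation $k$, for all $M$ of earlier generations.}
\end{equation}

We claim that, in frame $n'$ of generation $k$,
\begin{equation}\label{ind}
M_{ss}\le0\le M_{xx}\quad\text{for all $M$ of earlier generations.}
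\end{equation}
Assume this for $k$. Together with \eqref{order} and \eqref{past}, it shows that all matrices of generations up to $k$ have $\widehat M_{SS}\le C/\e$ and $|\widehat M_{TT}|\le C/\e$. By \eqref{next}, in frame $0$ of generation $k+1$ they satisfy $M'_{xx}\ge-C'$ and $M'_{ss}\le C'$, with $C'$ independent of $n$. In view of \eqref{far}, this proves \eqref{ind} for $k+1$. It also excludes conflicts between these matrices and those of index $n'$ in generation $k+1$.

It remains to consider a matrix $M'\in\mathcal L_j$, $j<n'$, of generation $k+1$. Let $M$ be given by \eqref{next}. Since $\varrho$ is small, \eqref{ladder} gives $\widehat M\le M_0$ on $e_S^\perp$. It also shows that either $\widehat M\ge M_0-\rho'I$, or $\widehat M_{SS}$ is larger than all the $SS$ entries on $\mathcal G^+$.

In particular $M$ satisfies \eqref{quad}. By \eqref{order} and \eqref{ind}, it conflicts neither with generations before $k$, nor with the sets of index less than $n'$ in generation $k$. It does not conflict with $\mathcal L^-_{n'}$, by Proposition \ref{block}(b). If $M^+>M$ for some $M^+\in\mathcal L^+_{n'}$, then parts (c) and (d) give $D^2u_*(\xi)<\gamma I+\varrho M'$ at a point $\xi\notin B^*$ with $|\xi|\le C_1$.

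To exclude this, and also a conflict with $\mathcal C$, we show that $M_*-\varrho M'$ is not definite, where $M_*=D^2u_*(\xi)-\gamma I$ and $\varrho R\le|\xi|\le C_1$. If $\xi\in B_*$, then $M_*=\varrho D^2P(\xi/\varrho)$, and Step 2 applies. Otherwise $M_*$ is bounded, and has an eigenvalue above $c$ and one below $-c$. This settles the case $j=0$. By \eqref{ladder}, it also excludes $M_*<\varrho M'$. For $j\ge1$ we have $M'_{ss}>0$, so $M_*>\varrho M'$ is excluded by Lemma \ref{path}(ii) and \eqref{ladder}.

\medskip\noindent\textbf{Step 4} (The operator).
We now fix $n$; in this step the constants may depend on all the parameters. In each generation, let $\Theta$ be the increment that reads as $\eta\e mI$ in frame $n'$. Work in frame $0$ of generation $0$. Let $\Sigma^+$ consist of all the copies of $\mathcal N$, and of all upper matrices lowered by the increment $\Theta$ of their generation. Let $\Sigma^-$ consist of all the copies of $\mathcal N$, and of all lower matrices raised by $\Theta$. We claim that
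\begin{equation}\label{cone}
\lambda_{\min}(M^+-M^-)\le-c\,|M^+-M^-|\qquad\text{for }M^\pm\in\Sigma^\pm .
\end{equation}

Within one copy of $\mathcal N$ this is \eqref{NN}. For any other pair, pass to frame $0$ of the later of the two generations. Up to a scalar factor, only four linear maps occur in this way. By \eqref{past}, both matrices are then bounded, uniformly in the generation. Their difference also has an eigenvalue of the required sign that is bounded away from zero. If the matrix of the later generation has been shifted, or if a matrix of the preceding generation has, this follows from Steps 2 and 3 and Proposition \ref{block}(a). In the remaining cases it follows from the strict inequalities in Step 2, or from \eqref{quad} together with \eqref{order} and \eqref{ind}. This proves \eqref{cone}. It also shows that distinct copies of $\mathcal N$ are at distance at least $c$.

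Choose the ellipticity ratio so large that \eqref{cone} implies $\mathcal P^-(M^+-M^-)\le0$, and set
\[
F_0(M)=\inf_{M^+\in\Sigma^+}\mathcal P^+(M-M^+).
\]
Then $F_0\le0$ on $\Sigma^+$ and $F_0\ge0$ on $\Sigma^-$, and $F_0$ is finite and uniformly elliptic. The operator $\widetilde F_0$ defined by \eqref{tilde} has the same properties, and it is smooth near the closed union of the copies of $\mathcal N_0$.

Take a locally finite partition of unity $\{\theta_i\}$ with compact supports, such that each support either lies where $\widetilde F_0$ is smooth or misses this union. Let $F_i=\widetilde F_0$ in the first case, and let $F_i$ be a mollification of $\widetilde F_0$ in the second. Put $F=\sum\theta_iF_i$. Since
\[
DF=\sum\theta_iDF_i+\sum(F_i-\widetilde F_0)D\theta_i,
\]
fine mollifications make $F$ smooth, uniformly elliptic and uniformly close to $\widetilde F_0$. The increments $\Theta$ are bounded below by $cI$. We thus obtain
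\begin{equation}\label{F}
\begin{gathered}
F=0\ \text{ on every copy of }\mathcal N_0,\\
F\le0\ \text{ on upper matrices lowered by }2\Theta,\\
F\ge0\ \text{ on lower matrices raised by }2\Theta .
\end{gathered}
\end{equation}

\noindent\textbf{Step 5} (Reproduction).
We modify $\mathcal U[V^\pm]$ in each selected cell by adding, in frame $n'$, the compactly supported function
\[
-\e m\rho'^3\Big[u_*+Q\circ\Pi^{-1}+\varrho^3\big(\mathcal U[U^\mp]-P\big)(\cdot/\varrho)\Big]\Big(\frac{\Pi(Z-Z_0)}{\rho'}\Big).
\]
Call the result $\mathcal V^\pm$. Outside the balls $Z_0+\rho'B^*$, the hessians of $\mathcal V^+$ are upper matrices. Inside them, by Proposition \ref{block}(d), they lie below upper matrices of $\mathcal C$ or of the next generation, with a margin $\rho^2I$ in the fast variables. This margin exceeds twice the increment of the next generation, which is at most $me^{O(n)}$. By \eqref{F}, $\mathcal V^+-\Theta\xi\cdot\xi$ is a supersolution in $B_R$. Likewise $\mathcal V^-+\Theta\xi\cdot\xi$ is a subsolution. This holds in every generation, for the equation written in its frames.

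Call a solution \emph{flat} for generation $k$ if, in frame $0$ of that generation and after a symmetry \eqref{sym}, it is defined in $B_R$ and satisfies $|u-P|\le\tau$ in $\Omega$. The barriers $\mathcal V^\pm$ equal $P$ in $\overline\Omega$. Hence every solution with $|u-P|\le\tau/2$ on $\partial B_R$ is flat for generation $0$.

Let $u$ be flat for generation $k$, and suppose that $|u-P|\le e_j\le\tau$ in $\Omega$ in frame $j<n'$. By Proposition \ref{flat}, after a symmetry we have $|u-P|\le\frac12\sigma r^4e_j$ on $\Gamma$. In this frame $|\Theta|\le2^{n'-j}\eta\e m$. We compare $u$ with the barriers in $\mathcal K$ and pass to frame $j+1$. This gives
\[
\mathcal V^--e_{j+1}\le u\le\mathcal V^++e_{j+1}\ \text{ in }B_R,\qquad e_{j+1}=\sigma e_j+C2^{n'-j}\eta\e m .
\]
If $j+1<n'$, both barriers equal $P$ in $\Omega$. So, starting from $e_0=\tau$, we may iterate, and we obtain
\[
e_{n'}\le\sigma^{n'}\tau+C\eta\e m\le C\eta\e m .
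\]
The product of the dilation factors used lies in $[\frac12,2]$, provided $\tau$ was taken small.

Now consider a selected cell. For $|Z-Z_0|\le\rho'$, the functions $V^\pm/(\e m)$ differ by $O(\eta)$ from the sum of $Q(Z-Z_0)$ and a quadratic polynomial whose hessian corresponds to $\widehat M=M_0$. In frame $0$ of the next generation we therefore have
\[
|u-P|\le C\eta/\rho^3=C\rho^{1/4}\le\tau\quad\text{in }\Omega .
\]
Thus $u$ is flat for generation $k+1$ in every selected cell. The number of these cells is $\mathsf N=e^{O(n)}m^{-5/2}$.

\medskip\noindent\textbf{Step 6} (Conclusion).
Let $u$ be a solution in $B_R$ with $|u-P|\le\tau/2$ on $\partial B_R$. After $4j$ generations we have $\mathsf N^{4j}$ disjoint balls in $B_{R/4}$, of radius at least $(\mathsf r/16)^j$, in each of which $u$ is flat.

We use Proposition \ref{flat} near two fixed points of $\Gamma$. The function $u$ is $C^2$ near both, and its hessians there differ by at least $c\mathsf K^j$. So each of our balls contains a ball of comparable radius in which $u\in C^2$ and $|D^2u-M|\le|M|/2$, for some matrix with $|M|\ge c\mathsf K^j$. In this smaller ball $|Du(\xi)-Du(\xi')|\ge c\mathsf K^j|\xi-\xi'|$ whenever $\xi-\xi'$ lies in a cone of fixed aperture.

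By \eqref{rates}, and up to a factor independent of $j$, the two integrals in Theorem \ref{main}, taken over $B_{R/4}$, are bounded below by
\[
\big(\mathsf N^4(\mathsf r/16)^4\mathsf K^p\big)^j=\big(e^{O(n)}\sigma^{-np}\big)^j
\]
and
\[
\big(\mathsf N^4(\mathsf r/16)^{4+(1-\alpha)p}\mathsf K^p\big)^j=\big(e^{O(n)}\sigma^{-np(5\alpha-3)/2}\big)^j,
\]
respectively. Here the implied constants depend only on $p$. If $\sigma$ was chosen small enough in terms of $p$ and $\alpha$, both bounds tend to infinity with $j$.

Finally, we replace $u$ by $R^{-2}u(R\xi)$, and we arrange $F(0)=0$ by translating $F$ and subtracting a quadratic polynomial from $u$. This completes the proof. \hfill$\square$

\section{Consequences for asymptotically convex operators}\label{slast}

It is shown in \cite[Section 9]{PT} that every viscosity solution is a locally uniform limit of $W^{2,p}$ solutions of modified equations. By the last assertion of Theorem \ref{main}, the modification cannot be avoided. Our solution has a uniform neighborhood in which no solution of the original equation has its hessian in $L^p(B_{1/2})$.

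The constant in the $W^{2,p}$ estimate of \cite{PT} depends on the modulus of convergence of $\mu F(\mu^{-1}\cdot)$ to $F^*$. This dependence is also necessary, for every positive exponent.

\begin{teo}
Let $p>0$. There are operators $F_j$ on $\mathcal S(4)$, with $F_j(0)=0$, common ellipticity constants and a common convex recession function, and solutions of $F_j(D^2u_j)=0$ in $B_1$, such that
\[
\sup_j\|u_j\|_{L^\infty(B_1)}<\infty,\qquad\int_{B_{1/2}}|D^2u_j|^p\longrightarrow\infty .
\]
\end{teo}
\begin{proof}
Take $F$ and $u$ from the proof of Theorem \ref{main}, and let $\lambda,\Lambda$ be the ellipticity constants of $F$. Following \cite{PT}, put
\[
F_j=\max\{F,\ \mathcal P^+_{\lambda/2,2\Lambda}-j\}.
\]
Its recession function is $\mathcal P^+_{\lambda/2,2\Lambda}$. Let $u_j$ be the solution with the boundary values of $u$; these solutions are uniformly bounded by the maximum principle.

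Any fixed number of generations in Steps 5 and 6 uses only the uniform ellipticity of the operator and its values on a bounded set of matrices. On that set $F_j=F$ for large $j$. So each of the lower bounds of Step 6 holds for $u_j$ when $j$ is large.
\end{proof}

\end{document}
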